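\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{nb}{Remark}

\title{Scattering below the ground state for the 3D modified
Zakharov--Kuznetsov equation with cylindrical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $3\le p<5$ and $\mu=\pm1$, we look at the equation
\[ u_t+\partial_x\big(\Delta u+\mu|u|^{p-1}u\big)=0,
\qquad (x,y)\in\R\times\R^2, \]
with $H^1$ data that are radial in $y$. If $\mu=-1$, every solution scatters.
If $\mu=1$, there is a solitary wave $Q$, and we obtain a dichotomy below its
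mass--energy. According to the size of the initial gradient, the solution either
scatters in both time directions or is unbounded in $H^1$ in both time
directions. The threshold is sharp.

The case $p=3$ is the three dimensional modified Zakharov--Kuznetsov equation.
The proof rests on a virial identity in the transverse variables, which is
nonlocal in $x$.
\end{abstract}

\section{Introduction}

This paper is about the long time behavior of large solutions of the generalized
Zakharov--Kuznetsov equation in three space dimensions. The powers considered are
mass supercritical and energy subcritical. They include the cubic one, which
gives the modified Zakharov--Kuznetsov equation of magnetized plasmas.

The Cauchy problem is well understood. In the cubic case, Gr\"unrock \cite{Gr14}
proved local well posedness in $H^s(\R^3)$ for $s>1/2$, and Kinoshita \cite{Ki}
treated small data in the critical space $H^{1/2}$; see \cite{Gr15} for higher
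powers. In dimension two, Farah, Linares and Pastor \cite{FLP} proved global
existence below the ground state, and scattering for small data. For large
solutions of Zakharov--Kuznetsov equations there are also local decay results
\cite{MMPP}, the instability of supercritical solitary waves \cite{dB}, and blow
up in finite or infinite time near the soliton of the 2D cubic equation
\cite{FHRY}. We know of no scattering theorem for arbitrary large data, with or
without symmetry, for either sign of the nonlinearity.

For the focusing Schr\"odinger equation, by contrast, the ground state is known
to be the threshold for scattering in many cases \cite{KM,HR,SZ}. What is missing
for equations of Korteweg--de Vries type is a virial identity. In dimension one,
Tao's monotonicity formula \cite{Tao07} is a substitute, and it leads to large
data scattering \cite{Do,FLPV}. But that formula is one dimensional and it is
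proved for the defocusing sign. We show here that in dimension three, in the
cylindrical class, the full Schr\"odinger picture holds: all defocusing solutions
scatter, and the ground state is the sharp threshold in the focusing case.

Our model is the rigidity argument of C\^ote, Kenig and Merle
\cite[Section 4]{CKM} for equivariant wave maps, which comes from the method of
\cite{KM}. They localize a virial identity whose main term is not the energy, and
prove by a variational lemma that this term is nevertheless coercive at the
energy levels under study. To carry this over we need an identity. Our equation
is Hamiltonian for the symplectic form $\int u\,\partial_x^{-1}v$, and the
transverse dilations $u\mapsto\lambda u(x,\lambda y)$ preserve this form. Their
generator formally satisfies
\begin{equation}\label{formal}
\frac{d}{dt}\,\frac12\int (y\cdot\nabla_yu+u)\,\partial_x^{-1}u
=\int|\nabla_yu|^2-\mu\,\frac{p-1}{p+1}\int|u|^{p+1}.
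\end{equation}
There is no weight in $x$, so the motion of the solution along the axis plays no
role. The right-hand side is coercive below the ground state when $p\ge3$ (Lemma
\ref{varlem}). The left-hand side is meaningless for $H^1$ solutions, because of
$\partial_x^{-1}$. The main point is that the low frequencies in $x$ can be cut
off at a cost that is small uniformly in time (Lemma \ref{virial}).

Several ideas come from elsewhere. Transverse virial identities were used for
blow up by Saut \cite{Sa} for the Kadomtsev--Petviashvili equations, where
$\partial_x^{-1}\nabla_yu$ is controlled by the energy, and by Martel \cite{Ma}
for the Schr\"odinger equation. Frequency localized Morawetz estimates go back to
\cite{CKSTT}. That different dilations define the same sets below the ground
state was observed in \cite{IMN}. Finally, we do not construct a critical
element. We pass from the virial estimate to scattering by the more direct route
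of Tao \cite{Tao04} and Dodson and Murphy \cite{DM}.

We do not prove scattering for data without symmetry, and that problem remains
open. Proposition \ref{nosym} is a partial result for such data.

Let us now fix the setting. For $3\le p<5$, $\mu\in\{-1,1\}$ and
$f(u)=\mu|u|^{p-1}u$, we consider real solutions of
\begin{equation}\label{zk}
\left\{\begin{array}{l}
u_t+\partial_x\big(\Delta u+f(u)\big)=0,\qquad (x,y)\in\R\times\R^2,\\
u|_{t=0}=u_0\in H^1(\R^3),
\end{array}\right.
\end{equation}
where $\Delta=\partial_x^2+\Delta_y$. The mass and the energy are
\[ M(u)=\int u^2,\qquad
E(u)=\frac12\int|\nabla u|^2-\frac{\mu}{p+1}\Pi(u),
\qquad\text{where }\ \Pi(u)=\int|u|^{p+1}. \]
The equation is invariant under $u\mapsto u(-t,-x,y)$, under rotations in $y$,
and under the scaling
$u\mapsto\lambda^{2/(p-1)}u(\lambda^3t,\lambda x,\lambda y)$. The scaling
multiplies $M$ by $\lambda^{-2s_p}$ and $E$ by $\lambda^{2(1-s_p)}$, where
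\[ s_p=\frac32-\frac2{p-1}\in\Big[\frac12,1\Big). \]
Let $Q\in H^1(\R^3)$ be the positive radial solution of $-\Delta Q+Q=Q^p$. If
$\mu=1$, then $Q(x-t,y)$ solves \eqref{zk}.

\subsection{Statement of the result}

{\bfseries Notations and assumptions.}

\medskip

A function is \emph{cylindrical} if it depends only on $(x,|y|)$. The norm and
the scalar product of $L^2(\R^3)$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. The
Fourier variable is $k=(\xi,\eta)\in\R\times\R^2$. The linear flow
$U(t)=e^{-t\partial_x\Delta}$ has symbol $e^{it\xi|k|^2}$. Solutions are those
given by Theorem \ref{lwp} below, and $(T_-,T_+)$ is their maximal interval of
existence.

For $\mu=1$, set $\sigma=(1-s_p)/s_p$ and define the scaling invariant sets
\begin{align*}
\cV&=\big\{u\in H^1\setminus\{0\}\ :\ M(u)^\sigma E(u)<M(Q)^\sigma E(Q)\big\},\\
\cV^+&=\big\{u\in\cV\ :\ M(u)^\sigma\|\nabla u\|^2<M(Q)^\sigma\|\nabla Q\|^2\big\},\\
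\cV^-&=\big\{u\in\cV\ :\ M(u)^\sigma\|\nabla u\|^2>M(Q)^\sigma\|\nabla Q\|^2\big\}.
\end{align*}
One has $\cV=\cV^+\cup\cV^-$ (Lemma \ref{varlem}). For the modified equation,
$p=3$ and $\sigma=1$.

\begin{thm}\label{main}
Let $3\le p<5$, let $u_0\in H^1(\R^3)$ be cylindrical, and let $u$ be the
solution of \eqref{zk}.
\begin{enumerate}
\item[\rm(a)] Assume that $\mu=-1$, or that $\mu=1$ and $u_0\in\cV^+$. Then $u$ is
global and scatters: there are $u^\pm\in H^1$ such that
\[ \|u(t)-U(t)u^\pm\|_{H^1}\to0\quad\text{as } t\to\pm\infty. \]
\item[\rm(b)] Assume that $\mu=1$ and $u_0\in\cV^-$. Then either $T_+<\infty$ and
$\|\nabla u(t)\|\to\infty$ as $t\to T_+$, or $T_+=\infty$ and
\[ \sup_{0\le t\le T}\|\nabla u(t)\|\ge c\,T^{\gamma_p}
\quad\text{for all large }T, \]
where $c>0$, and $\gamma_p>0$ depends only on $p$. The same holds for negative
times.
\end{enumerate}
\end{thm}

In particular the solitary wave is unstable in two ways.

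\begin{cor}\label{cor}
Let $\mu=1$. The solution with data $\lambda Q$ scatters if $0<\lambda<1$, and is
unbounded in $H^1$ in both time directions if $\lambda>1$. Every nonzero
cylindrical solution with $E\le0$ is unbounded in $H^1$ in both time directions.
\end{cor}

Without symmetry, the same identity excludes defocusing breathers, including
travelling ones.

\begin{prop}\label{nosym}
Let $\mu=-1$ and let $u_0\in H^1(\R^3)$ be arbitrary. For every unit vector
$e\in\R^2$ and every $T\ge1$,
\[ \frac1T\int_0^T\!\!\int_{|y\cdot e|\le T^{1/6}}|u|^{p+1}\,dx\,dy\,dt
\le C(u_0)\,T^{-1/6}. \]
If $u(t+\tau,\cdot)=u(t,\cdot-z_0)$ for all $t$, for some $\tau>0$ and
$z_0\in\R^3$, then $u\equiv0$.
\end{prop}

\begin{nb}
The threshold in Theorem \ref{main} cannot be raised. Indeed $Q(x-t,y)$ is
cylindrical, is bounded in $H^1$, and does not scatter.
\end{nb}

\begin{nb}
The symmetry is used only in Lemma \ref{tails}, to make $\Pi$ small far from the
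axis. It does not prevent a solution from splitting into pieces that move apart
along the axis, and we need no information on such pieces.
\end{nb}

\begin{nb}
We expect $T_+<\infty$ in case (b), but our argument does not give this.
\end{nb}

\section{Variational results and global well posedness in $\cV^+$}

In the first two lemmas, $\mu=1$. Set $\beta=(p-1)/4\in[1/2,1)$ and
$c_Q=\|\partial_xQ\|^2$. Since $Q$ is radial, the Pohozaev identities give
\begin{equation}\label{poh}
\|\nabla_yQ\|^2=\frac{p-1}{p+1}\Pi(Q)=2c_Q,\qquad E(Q)=s_pc_Q,\qquad
s_p=\frac{3\beta-1}{2\beta}.
\end{equation}
For $u\in H^1$, define
\[ a=\frac{\|u_x\|^2}{c_Q},\qquad b=\frac{\|\nabla_yu\|^2}{2c_Q},\qquad
\nu(u)=a^\beta b^{2\beta-1}, \]
with $b^0=1$. Denote the right-hand side of \eqref{formal} by
\[ K(u)=\|\nabla_yu\|^2-\frac{p-1}{p+1}\Pi(u). \]

\begin{lem}\label{gn}
If $M(u)\le M(Q)$, then
$\ \displaystyle\frac{p-1}{p+1}\Pi(u)\le\nu(u)\,\|\nabla_yu\|^2$.
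\end{lem}

\begin{proof}
By Weinstein's theorem \cite{We}, $Q$ is an optimizer of the Gagliardo--Nirenberg
inequality, that is
\[ \Pi(u)\le\Pi(Q)\Big(\frac{\|\nabla u\|^2}{3c_Q}\Big)^{3\beta}
\Big(\frac{M(u)}{M(Q)}\Big)^{1-\beta}. \]
Apply this to $u(\lambda^2x,\lambda^{-1}y)$. This function has the same $M$ and
$\Pi$ as $u$, and the squared norm of its gradient is
$c_Q(\lambda^4a+2\lambda^{-2}b)$. The infimum over $\lambda>0$ is
$3c_Q(ab^2)^{1/3}$. Hence
\begin{equation}\label{agn}
\Pi(u)\le\Pi(Q)\,(ab^2)^\beta=\Pi(Q)\,\nu(u)\,b,
\end{equation}
and we conclude by \eqref{poh}.
\end{proof}

The next lemma plays the part of the variational lemma of \cite{CKM}.

\begin{lem}\label{varlem}
Let $M(u)=M(Q)$ and $E(u)<E(Q)$. Then one of the following holds.
\begin{enumerate}
\item[\rm(i)] $u\in\cV^+$, $E(u)>0$ and
$\nu(u)\le\big(E(u)/E(Q)\big)^{3\beta-1}<1$.
\item[\rm(ii)] $u\in\cV^-$, $\nu(u)>1$ and $K(u)\le(p-1)\big(E(u)-E(Q)\big)<0$.
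\end{enumerate}
\end{lem}

\begin{proof}
Note that $a,b>0$, since $u\ne0$. From \eqref{poh} and the weighted
arithmetic--geometric mean inequality,
\begin{equation}\label{EK}
E(u)-\frac{K(u)}{p-1}=E(Q)\,\frac{\beta a+(2\beta-1)b}{3\beta-1}
\ \ge\ E(Q)\,\nu(u)^{1/(3\beta-1)}.
\end{equation}
If $\nu(u)\le1$, then $K(u)\ge0$ by Lemma \ref{gn}, and \eqref{EK} gives the
inequalities in (i). If $\nu(u)>1$, then \eqref{EK} gives the inequality in (ii).

It remains to compare $\|\nabla u\|^2=c_Q(a+2b)$ with $\|\nabla Q\|^2=3c_Q$. For
$b'\ge0$, let
\[ h(b')=\frac a2+b'-\frac1{2\beta}(ab'^2)^\beta,
\qquad\text{so that}\qquad h'(b')=1-a^\beta b'^{\,2\beta-1}. \]
By \eqref{agn}, $h(b)\le E(u)/c_Q<s_p$. If $a+2b'=3$, then $ab'^2\le1$, and so
$h(b')\ge\frac32-\frac1{2\beta}=s_p$.

If $\nu(u)<1$, then $h$ is increasing on $[0,b]$, so $h<s_p$ there. Thus
$a+2b'\ne3$ on $[0,b]$. Since $a=2h(0)<2$, we get $a+2b<3$. If $\nu(u)>1$, then
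$h$ is decreasing on $[b,\infty)$. Thus $a+2b'\ne3$ on that half-line, and
$a+2b>3$.
\end{proof}

\begin{prop}\label{gwp}
For $\mu=1$, the sets $\cV^+$ and $\cV^-$ are invariant under the flow. If
$\mu=-1$, or if $\mu=1$ and $u_0\in\cV^+$, then $u$ is global and bounded in
$H^1$.
\end{prop}

\begin{proof}
We use Theorem \ref{lwp}(i) below. The set $\cV$ is invariant by the conservation
laws. By Lemma \ref{varlem} and scaling, it is the disjoint union of the open sets
$\cV^+$ and $\cV^-$. Each of them is therefore invariant. In both cases of the
second statement, $\|u(t)\|_{H^1}$ is bounded in terms of $M$ and $E$, and so $u$
is global.
\end{proof}

\section{Local Cauchy problem revisited}

We need a scattering criterion in which only an $L^\infty$ norm is assumed small.
For a time interval $I$, write
\[ \|u\|_{q,r}=\|u\|_{L^q_xL^r_{y,t}(I\times\R^3)},\qquad
\cD F(t)=\int_0^tU(t-t')\,\partial_xF(t')\,dt'. \]
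Let $Y^0(I)$ be the Banach space of continuous $u:I\to L^2$ for which
\[ \|u\|_{Y^0}=\sup_{t\in I}\|u(t)\|+\sup_{t_0<\dots<t_n}
\Big(\sum_j\|U(-t_j)u(t_j)-U(-t_{j-1})u(t_{j-1})\|^2\Big)^{1/2} \]
is finite, and let $\|u\|_{Y^1}=\|u\|_{Y^0}+\|\nabla u\|_{Y^0}$. A \emph{solution}
of \eqref{zk} is a function that belongs to $Y^1$ on compact time intervals and
satisfies $u=U(t)u_0-\cD f(u)$.

For dyadic $N$, let $P_{\le N}$ be the multiplier with symbol $\psi(k/N)$. Here
$\psi$ is smooth and radial, equals $1$ for $|k|\le1$, and vanishes for
$|k|\ge2$. Let $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$.

\begin{thm}\label{lwp}
Let $3\le p<5$, $A\ge1$ and $\|u_0\|_{H^1}\le A$.
\begin{enumerate}
\item[\rm(i)] There is a unique solution on $I=[-\tau,\tau]$, where
$\tau=cA^{-m_0}\le1$ and $c,m_0>0$ depend only on $p$. It satisfies
\begin{equation}\label{locbd}
\|u\|_{Y^1(I)}\lesssim A,\qquad \|f(u)\|_{1,2}\lesssim A^p.
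\end{equation}
The maps $u_0\mapsto u\in Y^1(I)$ and $u_0\mapsto f(u)\in L^1_xL^2_{y,t}$ are
Lipschitz on this ball. If $u_0\in H^2$, then $u\in L^\infty(I;H^2)$. Mass, energy
and cylindrical symmetry are conserved.
\item[\rm(ii)] There are $N\ge1$ and $\e>0$, depending only on $A$ and $p$, such
that if
\[ \|P_{\le N}U(t)u_0\|_{L^\infty([0,\infty)\times\R^3)}\le\e, \]
then $T_+=\infty$, $u\in Y^1([0,\infty))$, and $U(-t)u(t)$ converges in $H^1$ as
$t\to+\infty$.
\end{enumerate}
\end{thm}

\subsection{Preliminary lemmas}

Linear estimates of the following kind can be found in \cite{LS,Gr14,HK}. We
prove the forms that we use. A pair $(q,r)$ is \emph{admissible} if
$2<q,r<\infty$ and $\frac1q+\frac1r\le\frac12$. We then set
\[ \gamma(q,r)=\frac32-\frac1q-\frac5r . \]

\begin{lem}\label{linear}
For $I=\R$, admissible $(q,r)$ and dyadic $N$,
\begin{align}
\|\partial_xU(t)g\|_{L^\infty}&\lesssim|t|^{-4/3}\|g\|_{L^1},\label{disp}\\
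\|\nabla U(t)g\|_{\infty,2}&\lesssim\|g\|,\label{kato}\\
\|P_NU(t)g\|_{q,r}&\lesssim N^{\gamma(q,r)}\|g\|,\label{str}\\
\|P_{\le N}\partial_xU(t)g\|_{15/4,\,15/4}&\le C_N\|g\|.\label{low}
\end{align}
\end{lem}

\begin{proof}
The integral in $\eta$ that defines the kernel of $\partial_xU(t)$ is Gaussian.
The kernel is therefore a constant multiple of
\[ \frac1t\int_\R e^{i\phi(\xi)}\,d\xi,\qquad
\phi(\xi)=t\xi^3+x\xi-\frac{|y|^2}{4t\xi}. \]
We have $|\phi'''|=6|t|+\frac{3|y|^2}{2|t|\xi^4}\ge6|t|$. Van der Corput's lemma on
each half-line gives \eqref{disp}. Together with Bernstein's inequality, this
yields
\begin{equation}\label{disp2}
\|P_{\le N}\partial_xU(t)g\|_{L^\infty}\le C_N(1+|t|)^{-4/3}\|g\|_{L^1}.
\end{equation}

For \eqref{kato}, change variables from $\xi$ to $\omega=\xi|k|^2$ and apply
Plancherel's theorem in $(t,y)$. The Jacobian satisfies
$\partial_\xi\omega=3\xi^2+|\eta|^2\ge|k|^2$.

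In \eqref{str} we may take $N=1$, by scaling. We regard $x$ as the evolution
variable and set $T(x)g=(P_1U(t)g)(x,\cdot)$. By \eqref{kato}, $T(x)$ is bounded
from $L^2(\R^3)$ to $L^2_{t,y}$, uniformly in $x$. The kernel of $T(x)T(x')^*$ is
the Fourier transform, at $(t-t',x-x',y-y')$, of a smooth compactly supported
density on the hypersurface $\{\omega=\xi|k|^2,\ k\ne0\}$. The Hessian of
$\xi|k|^2$ is the direct sum of the number $2\xi$ and of a $2\times2$ block with
trace $8\xi$ and determinant $12\xi^2-4|\eta|^2$. Its rank is at least two for
$k\ne0$. The Fourier transform of a smooth compactly supported density on a
hypersurface with two nonzero principal curvatures decays like the inverse of the
distance to the origin \cite{Li}. So the kernel is $O((1+|x-x'|)^{-1})$. The
theorem of Keel and Tao \cite[Theorem 1.2]{KT}, with this truncated decay of order
one, gives the bound in $L^q_xL^r_{y,t}$ for all admissible pairs.

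For \eqref{low}, interpolate \eqref{disp2} with the $L^2$ bound. The operator
$P_{\le N}^2\partial_x^2U(t)$ maps $L^{15/11}$ to $L^{15/4}$ with norm at most
$C_N(1+|t|)^{-28/45}$. This function belongs to $L^{15/8}(\R)$. Young's inequality
and the $TT^*$ argument conclude.
\end{proof}

\begin{lem}\label{Ylem}
The following estimates hold for $N\ge1$, with constants independent of $I$.
First,
\begin{equation}\label{Y0}
\|w\|_{4,4}\lesssim\|w\|_{Y^0},\qquad
\|P_{>N}w\|_{6,3}\lesssim N^{-1/3}\|w\|_{Y^0}.
\end{equation}
Next, if $(q,r)$ is admissible and $0<\gamma(q,r)<1$,
\begin{equation}\label{Y1}
\|u\|_{q,r}\lesssim\|u\|_{Y^1},\qquad
\|P_{>N}u\|_{q,r}\lesssim N^{\gamma(q,r)-1}\|u\|_{Y^1}.
\end{equation}
Finally, if $0\in I$,
\begin{equation}\label{duh}
\|\cD F\|_{Y^0}\lesssim\|F\|_{1,2},\qquad
\|P_{\le N}\cD F\|_{Y^0}\le C_N\|F\|_{15/11,\,15/11}.
\end{equation}
\end{lem}

\begin{proof}
We have $\gamma(4,4)=0$ and $\gamma(6,3)=-1/3$. For free waves, \eqref{Y0} and
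\eqref{Y1} follow from \eqref{str}. One uses the Littlewood--Paley inequality for
the $L^4$ bound, and sums a geometric series for the others.

Let $\rho=\min(q,r)>2$. If $u=\sum_j\mathbf 1_{I_j}(t)U(t)g_j$ with disjoint
intervals $I_j$, then Minkowski's inequality gives
$\|u\|_{q,r}^\rho\le\sum_j\|U(t)g_j\|_{q,r}^\rho$. Moreover, a right continuous
function of bounded $2$-variation with values in a Hilbert space is an $\ell^1$
sum of step functions $\sum_j\mathbf 1_{I_j}g_j$ with $\sum_j\|g_j\|^\rho\le1$, and
the $\ell^1$ norm is controlled by the supremum and the $2$-variation. This is the
embedding $V^2\subset U^\rho$ of \cite[Section 2]{HHK}. Hence the estimates pass
from free waves to $Y^0$ and $Y^1$.

The dual form of \eqref{kato} is
$\|\int_JU(-t)\partial_xF\,dt\|\lesssim\|\mathbf 1_JF\|_{1,2}$. For disjoint
intervals $J_j$, Minkowski's inequality gives
$\sum_j\|\mathbf 1_{J_j}F\|_{1,2}^2\le\|F\|_{1,2}^2$. This proves the first bound
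in \eqref{duh}. The second follows in the same way from \eqref{low}, since
$15/11<2$.
\end{proof}

Let $\|u\|_S=\|u\|_{4(p-1)/3,\,4(p-1)}$. This pair is admissible because $p\ge3$,
and its exponent $\gamma$ equals $s_p$. By H\"older's inequality and \eqref{Y0},
\begin{equation}\label{hold}
\|Vw\|_{1,2}\lesssim\|V\|_{4/3,4}\|w\|_{Y^0},\qquad
\big\||u|^{p-1}\big\|_{4/3,4}=\|u\|_S^{p-1}.
\end{equation}

\subsection{Proof of Theorem \ref{lwp} in the cases $p>3$ and $p=3$}

\begin{proof}[Proof of {\rm(i)}]
This part is the same in both cases. For small $\theta>0$, write
\[ \Big(\frac3{4(p-1)},\frac1{4(p-1)}\Big)
=\theta\Big(\frac12,\frac12\Big)+(1-\theta)\Big(\frac1q,\frac1r\Big). \]
Then $(q,r)$ is admissible and $0<\gamma(q,r)<1$. Since
$\|u\|_{2,2}\le|I|^{1/2}\|u\|_{Y^0}$, H\"older's inequality and \eqref{Y1} give
$\|u\|_S\lesssim|I|^{\theta/2}\|u\|_{Y^1}$.

We have $\nabla f(u)=f'(u)\nabla u$ and
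$|f'(u)-f'(\tilde u)|\lesssim(|u|+|\tilde u|)^{p-2}|u-\tilde u|$. So \eqref{hold}
gives, for $|I|\le2$,
\begin{multline*}
\|f(u)-f(\tilde u)\|_{1,2}+\|\nabla f(u)-\nabla f(\tilde u)\|_{1,2}\\
\lesssim|I|^{\theta/2}\big(\|u\|_{Y^1}+\|\tilde u\|_{Y^1}\big)^{p-1}
\|u-\tilde u\|_{Y^1}.
\end{multline*}
By \eqref{duh} and the contraction principle, we obtain existence, uniqueness,
\eqref{locbd} and Lipschitz dependence. Uniqueness implies that the symmetry is
preserved. Comparing $u$ with its translates and using the Lipschitz bound, we see
that $u\in L^\infty H^2$ when $u_0\in H^2$.

For such a solution, $u_t\in L^\infty H^{-1}$ and the mass is clearly conserved.
With $u_N=P_{\le N}u$, one has
\[ \frac{d}{dt}E(u_N)=\big\la\Delta u_N+f(u_N),\
\partial_x\big(P_{\le N}f(u)-f(u_N)\big)\big\ra. \]
This tends to $0$ boundedly as $N\to\infty$, so the energy is conserved. Both laws
extend to $H^1$ data by density.
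\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
Let $I=[0,T]$ with $T<T_+$. Set $\ell=U(t)u_0$ and $v=u-\ell=-\cD f(u)$, so that
$\|\ell\|_{Y^1}\lesssim A$. We claim that, given $\delta>0$, one can choose $N$ and
then $\e$, independently of $T$, such that
\begin{equation}\label{boot}
\|v\|_{Y^1(I)}\le1\quad\Longrightarrow\quad
\|v\|_{Y^1(I)}\le\delta+C_0A\,\|v\|_{Y^1(I)}^{p-1},
\end{equation}
where $C_0$ depends only on $p$. Both $v$ and its first derivatives in space are
constant multiples of $\cD(|u|^{p-1}w)$, where $w$ is $u$ or a first derivative of
$u$. Under the assumption in \eqref{boot}, $\|w\|_{Y^0}\lesssim A$.

\medskip
\emph{Case $p>3$.} The pair $(8/3,8)$ is admissible, with $\gamma=1/2$. By
\eqref{Y1},
\[ \|P_{\le N}\ell\|_S^{p-1}\le\e^{p-3}\|P_{\le N}\ell\|_{8/3,8}^2
\lesssim\e^{p-3}A^2,\qquad
\|P_{>N}\ell\|_S\lesssim N^{s_p-1}A. \]
By \eqref{duh} and \eqref{hold},
$\|v\|_{Y^1}\lesssim A\big(\|\ell\|_S^{p-1}+\|v\|_{Y^1}^{p-1}\big)$, and
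\eqref{boot} follows.

\medskip
\emph{Case $p=3$.} Now $\|\ell\|_S$ need not be small, and we also use the second
estimate in \eqref{duh}. Write $u^2=\ell z+v^2$ with $z=\ell+2v$, so that
$\|z\|_{Y^1}\lesssim A$. By \eqref{hold}, the term $v^2w$ contributes
$O(A\|v\|_{Y^1}^2)$. We decompose $\ell zw=F_1+F_2+F_3$, where
\begin{align*}
F_1&=(P_{>N}\ell)\,z\,w+(P_{\le N}\ell)(P_{>N}z)\,w,\\
F_2&=(P_{\le N}\ell)(P_{\le N}z)(P_{>N}w),\\
F_3&=(P_{\le N}\ell)(P_{\le N}z)(P_{\le N}w).
\end{align*}
By \eqref{hold} and \eqref{Y1}, $\|F_1\|_{1,2}\lesssim N^{-1/2}A^3$. The pair
$(12/5,12)$ is admissible with $\gamma=2/3$, so \eqref{Y0} and \eqref{Y1} give
\[ \|F_2\|_{1,2}\le\|P_{\le N}\ell\|_{12/5,12}\,\|P_{\le N}z\|_{12/5,12}\,
\|P_{>N}w\|_{6,3}\lesssim N^{-1/3}A^3. \]
Finally $F_3=P_{\le8N}F_3$, and in space-time Lebesgue norms
\[ \|F_3\|_{L^{15/11}}\le\|P_{\le N}\ell\|_{L^\infty}^{1/15}\,
\|P_{\le N}\ell\|_{L^4}^{14/15}\,\|P_{\le N}z\|_{L^4}\,\|P_{\le N}w\|_{L^4}
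\lesssim\e^{1/15}A^3. \]
By \eqref{duh},
$\|\cD(\ell zw)\|_{Y^0}\lesssim(N^{-1/3}+C_N\e^{1/15})A^3$. This proves
\eqref{boot}.

\medskip
Choose $\delta<1/2$ such that $C_0A(2\delta)^{p-1}<\delta$. The function
$T\mapsto\|v\|_{Y^1([0,T])}$ vanishes at $0$. It is continuous, by \eqref{duh}
applied to $f(u)$ and $\nabla f(u)$ restricted to short intervals. By
\eqref{boot} it never equals $2\delta$. Hence $u$ is bounded in $Y^1([0,T_+))$, and
$T_+=\infty$ by (i). Since $U(-t)u(t)$ has finite $2$-variation in $H^1$, it has a
limit at $+\infty$.
\end{proof}

\section{Rigidity property}

Fix a smooth even function $\varphi$ on $\R$ such that $0\le\varphi''\le1$,
$\varphi''=1$ on $[-2,2]$, and $\varphi''=0$ outside $[-3,3]$. For $R\ge1$ we use
the two weights
\[ \Phi(y)=R^2\varphi(|y|/R)\qquad\text{and}\qquad
\Phi(y)=R^2\varphi(y\cdot e/R),\quad|e|=1. \]
Both satisfy $0\le\nabla^2\Phi\le\mathrm{Id}$, $|\nabla\Phi|\lesssim R$ and
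$|\Delta^2\Phi|\lesssim R^{-2}$.

We split $u=u^l+u^h$, where $u^l$ is the part of $u$ with Fourier support in
$\{|\xi|<R^{-4}\}$. By the Cauchy--Schwarz inequality in $\xi$,
\begin{equation}\label{bern}
\sup_x\|u^l(x,\cdot)\|_{L^2_y}\lesssim R^{-2}\|u\|.
\end{equation}
The truncated form of the right-hand side of \eqref{formal} is
\[ K_\Phi(u)=\int\nabla^2\Phi(\nabla_yu^h,\nabla_yu^h)
-\mu\,\frac{p-1}{2(p+1)}\int\Delta\Phi\,|u|^{p+1}. \]
The following lemma requires no symmetry and no sign condition.

\begin{lem}\label{virial}
Let $T,R,A\ge1$, and let $u$ be a solution on $[0,T]$ with
$\sup_{[0,T]}\|u(t)\|_{H^1}\le A$. Then, with $m=m_0+p+1$,
\[ \Big|\frac1T\int_0^TK_\Phi(u(t))\,dt\Big|
\lesssim A^m\Big(\frac{R^5}T+\frac1R\Big). \]
\end{lem}

\begin{proof}
Let $\cA=\nabla\Phi\cdot\nabla_y+\frac12\Delta\Phi$, and let $J$ be the Fourier
multiplier with symbol $(i\xi)^{-1}\mathbf 1_{|\xi|\ge R^{-4}}$. These two
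operators are skew-symmetric and commute, and $\partial_xJu=u^h$. Define
\[ Z(t)=\frac12\la J\cA u(t),u(t)\ra. \]
Since $\|\cA u\|\lesssim RA$ and $\|J\|\le R^4$, we have $|Z|\lesssim R^5A^2$.

Assume first that $u\in L^\infty H^2$. The operator $J\cA$ is symmetric, so
\begin{align*}
Z'&=-\big\la J\cA u,\partial_x(\Delta u+f(u))\big\ra
=\big\la\cA u^h,\Delta u+f(u)\big\ra\\
&=\la\cA u^h,\Delta u^h\ra+\la\cA u,f(u)\ra-\la\cA u^l,f(u)\ra.
\end{align*}
Integration by parts gives
\begin{align*}
\la\cA u^h,\partial_x^2u^h\ra&=-\la\cA u_x^h,u_x^h\ra=0,\\
\la\cA u^h,\Delta_yu^h\ra&=-\int\nabla^2\Phi(\nabla_yu^h,\nabla_yu^h)
+\frac14\int\Delta^2\Phi\,(u^h)^2,\\
\la\cA u,f(u)\ra&=\mu\Big(\frac12-\frac1{p+1}\Big)\int\Delta\Phi\,|u|^{p+1}.
\end{align*}
Therefore, for any interval $I=[t_1,t_2]$,
\begin{equation}\label{vid}
\int_IK_\Phi(u)\,dt=Z(t_1)-Z(t_2)+\frac14\int_I\!\int\Delta^2\Phi\,(u^h)^2\,dt
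-\int_I\la\cA u^l,f(u)\ra\,dt.
\end{equation}

Now let $|I|\le\tau=cA^{-m_0}$. Since $\cA u^l=(\cA u)^l$, the bounds
\eqref{bern} and \eqref{locbd} give
\[ \int_I|\la\cA u^l,f(u)\ra|\,dt\le\|\cA u^l\|_{\infty,2}\,\|f(u)\|_{1,2}
\lesssim R^{-2}\cdot RA\cdot A^p. \]
The same estimate and Theorem \ref{lwp}(i) show that every term of \eqref{vid}
depends continuously on $u(t_1)\in H^1$. So \eqref{vid} holds on $I$ for all $H^1$
solutions.

Divide $[0,T]$ into $O(TA^{m_0})$ such intervals and add the identities. The terms
$Z(t_j)$ telescope, and we obtain
\[ \Big|\int_0^TK_\Phi(u)\,dt\Big|\lesssim R^5A^2+TR^{-2}A^2+TR^{-1}A^{m}.
\qedhere \]
\end{proof}

Set $\kappa=\frac{5-p}{2(p+1)}\in(0,\frac14]$.

\begin{lem}\label{tails}
If $u\in H^1$ is cylindrical and $R\ge1$, then
\[ \|u\|_{L^{p+1}(|y|\ge R)}+\|u^l\|_{L^{p+1}}\lesssim R^{-\kappa}\|u\|_{H^1}. \]
\end{lem}

\begin{proof}
For radial $g$ on $\R^2$, one has
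$|y|\,g(y)^2\lesssim\|g\|_{L^2_y}\|\nabla g\|_{L^2_y}$. Moreover
$\sup_x\|u(x,\cdot)\|_{L^2_y}^2\le\|u\|\,\|u_x\|$. Hence
\[ \int_{|y|\ge R}u^4\lesssim\frac1R\int\|u\|_{L^2_y}^3\|\nabla_yu\|_{L^2_y}\,dx
\lesssim\frac1R\|u\|_{H^1}^4. \]
By the Gagliardo--Nirenberg inequality in $y$ and \eqref{bern},
\[ \int(u^l)^4\lesssim\int\|u^l\|_{L^2_y}^2\|\nabla_yu^l\|_{L^2_y}^2\,dx
\lesssim R^{-4}\|u\|_{H^1}^4. \]
We conclude by interpolation with the embedding $H^1\subset L^6$.
\end{proof}

\begin{thm}[Rigidity property]\label{rigidity}
Under the assumptions of Theorem \ref{main}{\rm(a)}, there is $C=C(u_0)$ such that
\[ \frac1T\int_0^T\Pi(u(t))\,dt\le C\,T^{-\kappa/6}\qquad\text{for all }T\ge1. \]
In particular, if the trajectory of $u$ is precompact in $H^1$ up to translations,
then $u\equiv0$.
\end{thm}

\begin{proof}
By Proposition \ref{gwp}, $u$ is global and bounded in $H^1$. Constants may depend
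on $u_0$. We take the radial weight, for which $\nabla^2\Phi=\mathrm{Id}$ on
$\{|y|\le2R\}$ and $0\le\Delta\Phi\le2$. We claim that, for large $R$ and all $t$,
\begin{equation}\label{coer}
K_\Phi(u(t))\ge c\,\Pi(u(t))-CR^{-\kappa},\qquad c>0.
\end{equation}
If $\mu=-1$, this follows at once from Lemma \ref{tails}.

Let $\mu=1$. After rescaling, $M(u)=M(Q)$. By Lemma \ref{varlem} and conservation
of energy, $\nu(u(t))\le\nu_0<1$ for all $t$. Let $\chi(y)=\chi_1(y/R)$, where
$\chi_1$ is smooth, $0\le\chi_1\le1$, $\chi_1=1$ for $|y|\le1$, and $\chi_1=0$ for
$|y|\ge2$. Set $g=\chi u^h$. Then $M(g)\le M(Q)$, $\|g_x\|\le\|u_x\|$, and
\begin{equation}\label{ims}
\|\nabla_yg\|^2=\int\chi^2|\nabla_yu^h|^2-\int\chi\Delta\chi\,(u^h)^2
\le\int_{|y|\le2R}|\nabla_yu^h|^2+CR^{-2}.
\end{equation}
In particular $\|\nabla_yg\|^2\le\|\nabla_yu\|^2+CR^{-2}$. The function
$a^\beta b^{2\beta-1}$ is nondecreasing in each variable and uniformly continuous
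on bounded sets. So, for $R$ large independently of $t$,
\[ \nu(g)\le\nu_1:=\frac{1+\nu_0}2<1. \]
By \eqref{ims} and Lemma \ref{gn},
\[ K_\Phi(u)\ge\|\nabla_yg\|^2-\frac{p-1}{p+1}\Pi(u)-CR^{-2}
\ge\frac{p-1}{p+1}\Big(\frac{\Pi(g)}{\nu_1}-\Pi(u)\Big)-CR^{-2}. \]
Since $u-g=(1-\chi)u+\chi u^l$, Lemma \ref{tails} gives
$\Pi(g)\ge\Pi(u)-CR^{-\kappa}$. This proves \eqref{coer}.

Combining \eqref{coer} with Lemma \ref{virial}, we get
\[ \frac1T\int_0^T\Pi(u(t))\,dt\le C\Big(\frac{R^5}T+R^{-\kappa}\Big). \]
For large $T$ we choose $R=T^{1/6}$. For bounded $T$ the estimate is trivial.

Finally, $\Pi$ has a positive lower bound on any precompact set of functions with
a fixed positive mass. This gives the last statement.
\end{proof}

\section{Proofs of Theorem \ref{main}, Corollary \ref{cor} and Proposition
\ref{nosym}}

\begin{proof}[Proof of Theorem \ref{main}]
By the symmetry $u\mapsto u(-t,-x,y)$, it is enough to consider positive times.

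\medskip
(a) By Proposition \ref{gwp}, $\sup_t\|u(t)\|_{H^1}\le A$ for some $A\ge1$. Let
$N$ and $\e$ be given by Theorem \ref{lwp}(ii). We look for a time $T$ at which
that criterion applies. For $t\ge T$,
\[ U(t-T)u(T)=U(t)u_0-\int_0^TU(t-t')\,\partial_xf(u(t'))\,dt'. \]
By \eqref{disp2},
\begin{equation}\label{crit}
\sup_{t\ge T}\|P_{\le N}U(t-T)u(T)\|_{L^\infty}
\le\sup_{t\ge T}\|P_{\le N}U(t)u_0\|_{L^\infty}+C_NH(T),
\end{equation}
where
\[ H(T)=\int_0^T(1+T-t')^{-4/3}\,\|u(t')\|_{L^p}^p\,dt'. \]

The first term in \eqref{crit} tends to $0$ as $T\to\infty$. Indeed, this follows
from \eqref{disp2} when $u_0$ is the $x$-derivative of a Schwartz function. Such
functions are dense in $L^2$, and $P_{\le N}U(t)$ is bounded from $L^2$ to
$L^\infty$ uniformly in $t$.

For the second term, H\"older's inequality gives
$\|u\|_{L^p}^p\le M(u)^{\frac1{p-1}}\Pi(u)^{\frac{p-2}{p-1}}$. The kernel
$(1+t)^{-4/3}$ is integrable on $(0,\infty)$. By Fubini's theorem, Jensen's
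inequality and Theorem \ref{rigidity},
\[ \frac1T\int_0^TH(t)\,dt\lesssim\frac1T\int_0^T\|u(t)\|_{L^p}^p\,dt
\longrightarrow0\quad\text{as }T\to\infty. \]
Hence $H(T_n)\to0$ along some sequence $T_n\to\infty$. For large $n$, the
right-hand side of \eqref{crit} at $T=T_n$ is at most $\e$. Theorem \ref{lwp}(ii),
applied to the data $u(T_n)$, shows that $U(-t)u(t)$ converges in $H^1$.

\medskip
(b) If $T_+<\infty$, then $\|\nabla u(t)\|\to\infty$ by Theorem \ref{lwp}(i) and
conservation of mass. Assume that $T_+=\infty$, and rescale so that $M(u)=M(Q)$.
By Proposition \ref{gwp} and Lemma \ref{varlem},
\[ K(u(t))\le-\delta\quad\text{for all }t,\qquad
\delta=(p-1)\big(E(Q)-E(u_0)\big)>0. \]
Let $T\ge1$ and $A=1+\sup_{[0,T]}\|u(t)\|_{H^1}$, and take the radial weight. We
have $\nabla^2\Phi\le\mathrm{Id}$, $\|\nabla_yu^h\|\le\|\nabla_yu\|$ and
$\Delta\Phi\ge2\cdot\mathbf 1_{|y|\le2R}$. So Lemma \ref{tails} gives, on $[0,T]$,
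\[ K_\Phi(u)\le K(u)+\frac{p-1}{p+1}\int_{|y|\ge2R}|u|^{p+1}
\le-\delta+CA^{p+1}R^{-\kappa}. \]
Lemma \ref{virial} with $R=T^{1/6}$ yields $\delta\lesssim A^mT^{-\kappa/6}$. As
the mass is conserved, this is the conclusion, with $\gamma_p=\kappa/(6m)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{poh},
\[ M(\lambda Q)^\sigma E(\lambda Q)=c_QM(Q)^\sigma
\Big(\frac32\lambda^{2\sigma+2}-\frac1{2\beta}\lambda^{2\sigma+p+1}\Big). \]
This function of $\lambda>0$ has a single critical point, which is a strict
maximum. That point is $\lambda=1$, because
$2\sigma s_p+3=\frac{2(p+1)}{p-1}$. So $\lambda Q\in\cV^+$ for $\lambda<1$, and
$\lambda Q\in\cV^-$ for $\lambda>1$. Nonzero data with $E\le0$ lie in $\cV^-$, by
Lemma \ref{varlem} and scaling. We conclude by Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nosym}]
The solution is global and bounded in $H^1$. For the weight
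$\Phi=R^2\varphi(y\cdot e/R)$ and $\mu=-1$,
\[ K_\Phi(u)\ge\frac{p-1}{2(p+1)}\int_{|y\cdot e|\le2R}|u|^{p+1}. \]
Lemma \ref{virial} with $R=T^{1/6}$ gives the estimate.

Suppose now that $u(t+\tau,\cdot)=u(t,\cdot-z_0)$, with $z_0=(x_0,y_0)$. Since
$y_0\in\R^2$, we can choose $e$ orthogonal to $y_0$. For each $\rho>0$, the
function $t\mapsto\int_{|y\cdot e|\le\rho}|u(t)|^{p+1}$ is then continuous,
nonnegative and $\tau$-periodic. By the estimate, its mean is zero. Hence
$u\equiv0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{dB} A. de Bouard, \emph{Stability and instability of some nonlinear
dispersive solitary waves in higher dimension}, Proc. Roy. Soc. Edinburgh Sect. A
\textbf{126} (1996).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao,
\emph{Global well-posedness and scattering for the energy-critical nonlinear
Schr\"odinger equation in $\R^3$}, Ann. of Math. \textbf{167} (2008).

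\bibitem{CKM} R. C\^ote, C. E. Kenig and F. Merle, \emph{Scattering below critical
energy for the radial 4D Yang-Mills equation and for the 2D corotational wave map
system}, Comm. Math. Phys. \textbf{284} (2008).

\bibitem{Do} B. Dodson, \emph{Global well-posedness and scattering for the
defocusing, mass-critical generalized KdV equation}, Ann. PDE \textbf{3} (2017).

\bibitem{DM} B. Dodson and J. Murphy, \emph{A new proof of scattering below the
ground state for the 3D radial focusing cubic NLS}, Proc. Amer. Math. Soc.
\textbf{145} (2017).

\bibitem{FHRY} L. G. Farah, J. Holmer, S. Roudenko and K. Yang, \emph{Blow-up in
finite or infinite time of the 2D cubic Zakharov--Kuznetsov equation}, preprint,
2018.

\bibitem{FLP} L. G. Farah, F. Linares and A. Pastor, \emph{A note on the 2D
generalized Zakharov--Kuznetsov equation: local, global, and scattering results},
J. Differential Equations \textbf{253} (2012).

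\bibitem{FLPV} L. G. Farah, F. Linares, A. Pastor and N. Visciglia, \emph{Large
data scattering for the defocusing supercritical generalized KdV equation}, Comm.
Partial Differential Equations \textbf{43} (2018).

\bibitem{Gr14} A. Gr\"unrock, \emph{A remark on the modified Zakharov--Kuznetsov
equation in three space dimensions}, Math. Res. Lett. \textbf{21} (2014).

\bibitem{Gr15} A. Gr\"unrock, \emph{On the generalized Zakharov--Kuznetsov equation
at critical regularity}, preprint, 2015.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering
for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire \textbf{26} (2009).

\bibitem{HK} S. Herr and S. Kinoshita, \emph{The Zakharov--Kuznetsov equation in
high dimensions: small initial data of critical regularity}, J. Evol. Equ.
\textbf{21} (2021).

\bibitem{HR} J. Holmer and S. Roudenko, \emph{A sharp condition for scattering of
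the radial 3D cubic nonlinear Schr\"odinger equation}, Comm. Math. Phys.
\textbf{282} (2008).

\bibitem{IMN} S. Ibrahim, N. Masmoudi and K. Nakanishi, \emph{Scattering threshold
for the focusing nonlinear Klein--Gordon equation}, Anal. PDE \textbf{4} (2011).

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J.
Math. \textbf{120} (1998).

\bibitem{KM} C. E. Kenig and F. Merle, \emph{Global well-posedness, scattering and
blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the
radial case}, Invent. Math. \textbf{166} (2006).

\bibitem{Ki} S. Kinoshita, \emph{Well-posedness for the Cauchy problem of the
modified Zakharov--Kuznetsov equation}, Funkcial. Ekvac. \textbf{65} (2022).

\bibitem{LS} F. Linares and J.-C. Saut, \emph{The Cauchy problem for the 3D
Zakharov--Kuznetsov equation}, Discrete Contin. Dyn. Syst. \textbf{24} (2009).

\bibitem{Li} W. Littman, \emph{Fourier transforms of surface-carried measures and
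differentiability of surface averages}, Bull. Amer. Math. Soc. \textbf{69} (1963).

\bibitem{Ma} Y. Martel, \emph{Blow-up for the nonlinear Schr\"odinger equation in
nonisotropic spaces}, Nonlinear Anal. \textbf{28} (1997).

\bibitem{MMPP} A. J. Mendez, C. Mu\~noz, F. Poblete and J. C. Pozo, \emph{On local
energy decay for large solutions of the Zakharov--Kuznetsov equation}, Comm.
Partial Differential Equations \textbf{46} (2021).

\bibitem{Sa} J.-C. Saut, \emph{Remarks on the generalized Kadomtsev--Petviashvili
equations}, Indiana Univ. Math. J. \textbf{42} (1993).

\bibitem{SZ} Q. Su and Z. Zhao, \emph{Scattering below the ground state for the
three-dimensional focusing energy-critical NLS}, arXiv:2609.30228.

\bibitem{Tao04} T. Tao, \emph{On the asymptotic behavior of large radial data for a
focusing non-linear Schr\"odinger equation}, Dyn. Partial Differ. Equ. \textbf{1}
(2004).

\bibitem{Tao07} T. Tao, \emph{Two remarks on the generalised Korteweg--de Vries
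equation}, Discrete Contin. Dyn. Syst. \textbf{18} (2007).

\bibitem{We} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp
interpolation estimates}, Comm. Math. Phys. \textbf{87} (1983).

\end{thebibliography}

\end{document}
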